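# Riesz bases of exponentials for polytopes equidecomposable with a cube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a polytope in $\mathbb R^d$, not necessarily convex or connected, has a Riesz basis of exponentials whenever it can be cut into finitely many polytopes whose translates form a cube.

## 1. Introduction

A square integrable function on a cube has an orthogonal expansion in exponentials. For most other sets $S\subset\mathbb R^d$ this is too much to ask. One looks instead for $\Lambda\subset\mathbb R^d$ such that $\{e^{2\pi i\langle\lambda,x\rangle}\}_{\lambda\in\Lambda}$ is a *Riesz basis* in $L^2(S)$. This means that $f\mapsto\hat f|_\Lambda$ is an isomorphism of $L^2(S)$ onto $\ell^2(\Lambda)$.

Such bases exist for bounded sets which multi-tile by a lattice [GL, K] and for zonotopes [DL]. The first set without one was found in [KNO], and balls and triangles are now known to be examples [W, OC]. Chen and Zheng [CZ] proved that a convex body with such a basis is a centrally symmetric polytope with centrally symmetric facets. Our starting point is the following theorem of Kozma and Nitzan.

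**Theorem 1** ([KN1, KN2]). *A finite union $S$ of boxes with edges parallel to the axes has a Riesz basis of exponentials. If $S\subset[0,1]^d$, the frequencies can be taken in $\mathbb Z^d$.*

By a *polytope* we mean a finite union of full-dimensional convex polytopes. Two polytopes are *equidecomposable by translations* if one can be cut into finitely many polytopes whose translates partition the other. The cuts may have any directions.

**Theorem 2.** *Every polytope $S\subset\mathbb R^d$ which is equidecomposable with a cube by translations has a Riesz basis of exponentials.*

This contains the existence statement of Theorem 1 and the theorem of [DL]. It also covers every finite union of non-overlapping zonotopes in arbitrary positions. Its hypothesis is the one which Lev and Liu [LL] showed to be necessary for an orthogonal basis. Together with [CZ] it settles the convex case in all dimensions.

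**Corollary.** *A convex body has a Riesz basis of exponentials if and only if it is a centrally symmetric polytope with centrally symmetric facets.*

In [KN1, KN2] the set is folded onto a torus, and bases for the level sets of the multiplicity function are combined. When the facets are slanted, there is no reason for these level sets to have bases. We fold in the same way but let the level sets interact: small displacements of the frequencies act on them as a matrix of Fourier multipliers.

This suggests a linear problem. Fix a finite family $\mathcal H$ of linear hyperplanes with trivial intersection. An *$\mathcal H$-polytope* is one whose facets are parallel to members of $\mathcal H$. A *system* $X$ consists of two finite lists of $\mathcal H$-polytopes, the *left sheets* $A_i$ and the *right sheets* $B_j$. It is *solvable* if some matrix of bounded Fourier multipliers has an invertible compression
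$$\bigoplus L^2(A_i)\longrightarrow\bigoplus L^2(B_j).$$
Systems are added by joining their lists. The *pair* $\langle P\rangle$ is the system with one sheet $P$ on each side.

We say that $X$ has *size at most $R$* if its sheets lie in the ball of radius $R$ and are made of at most $R$ convex $\mathcal H$-polytopes in total. Put $\Phi(X)=\sum\Phi(A_i)-\sum\Phi(B_j)$, where $\Phi$ is the vector of Hadwiger functionals recalled in §2.1. Our main lemma is the following.

**Lemma 1.** *For every $R$ there is $R'=R'(R,\mathcal H)$ with the following property. If $X$ has size at most $R$ and $\Phi(X)=0$, then $X+\sum_{i\le R'}\langle P_i\rangle$ is solvable for some convex $\mathcal H$-polytopes $P_i$ in the ball of radius $R'$.*

This cannot be proved by dissection alone. A compression only cuts parallel to $\mathcal H$, and by Dehn's theorem such cuts need not turn a rectangle into another of the same area.

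The pairs $\langle P_i\rangle$ have to be carved out of $S$ itself. After proving Lemma 1 in §3 and folding in §4, we obtain a small supply of pairs in §5, and shrink the rest of the problem until that supply is enough.

## 2. Preliminaries

By Theorem 1 we may assume $d\ge2$. Sets are taken modulo null sets. We write $e(t)=e^{2\pi it}$, $\tau_tf=f(\cdot-t)$ and $Q=[0,1]^d$. After a linear change of variables, $\mathcal H$ contains the coordinate hyperplanes. An *$\mathcal H$-function* is an integer combination of indicators of $\mathcal H$-polytopes. In the proof of Theorem 2, $\mathcal H$ is the set of facet directions of $S$.

### 2.1. Hadwiger functionals

For a hyperplane $W$ fix a vector $v\notin W$. Take the jumps of $f$ across the hyperplanes parallel to $W$, move them to $W$ along $v$, and call their sum $\partial_Wf$.

The Hadwiger functionals [H] of $\mathcal H$ are defined by induction on the dimension. They are the volume $\int f$ and, in dimension at least two, the functionals $H(\partial_Wf)$. Here $W\in\mathcal H$, and $H$ is a Hadwiger functional of the family $\mathcal H|W$ cut on $W$ by the other hyperplanes. Let $\Phi$ be the vector of all of them.

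These functionals are additive and translation invariant on all polytopes. Each is homogeneous of a degree between $1$ and $d$, and is multiplied by a sign under $x\mapsto-x$. Two functions with the same periodization by a lattice have the same $\Phi$.

All the functionals except the volume vanish on a convex polytope whose opposite facets are translates of each other, such as a cube or a polytope from the corollary. So they vanish on $S$. This is the only property of $S$ that we use.

### 2.2. Lattices

Let $\Psi(\xi)=\sum\prod_{i=1}^d|\langle u_i,\xi\rangle|^{-1}$, summed over the bases of unit vectors $u_i$ which span intersections of members of $\mathcal H$. By Brion's formula [B], a convex $\mathcal H$-polytope $P$ satisfies
$$\hat 1_P(\xi)=\sum_{v\text{ vertex}}c_v(\xi)\,e(-\langle v,\xi\rangle),\qquad |c_v|\le C\Psi,\tag{1}$$
where $c_v$ is homogeneous of degree $-d$ and depends only on the cone at $v$.

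Call a lattice $L$ *good* if $\sum_{\xi\in L^*\setminus0}\Psi(\xi)|\xi|^{-\gamma}<\infty$ for all $\gamma>0$. This property passes to dilates and to commensurable lattices. The next lemma is a crude relative of Skriganov's estimates [S].

**Lemma 2.** *Let $f$ be an $\mathcal H$-function and $\gamma>0$.*

*(a) If $L_0$ is good and $\int f=0$, then the periodization of $f$ by $L_0/N$ is $O(N^\gamma)$.*

*(b) For almost every basis $\beta_1,\dots,\beta_d$ the dual lattice is good, and the following holds. If $\kappa\le N$ is a power of $2$ and $L^*$ is generated by $\kappa N\beta_1,\dots,\kappa N\beta_{d-1},N\beta_d$, then*
$$\sum_{l\in L}f(x+l)=\frac1{\operatorname{covol}L}\sum_{j\in\mathbb Z}\hat f(jN\beta_d)\,e(jN\langle\beta_d,x\rangle)+O(N^\gamma).$$

*Proof.* Let the $\beta_i$ be independent standard Gaussian vectors and write $k\beta=\sum k_i\beta_i$. For $d/(d+\gamma)<p<1$ we have $\mathbb E\Psi(k\beta)^p=C|k|^{-dp}$. Let $\Sigma_\kappa$ be the sum of $\Psi(k\beta)|k|^{-\gamma}$ over the $k\in(\kappa\mathbb Z)^{d-1}\times\mathbb Z$ off the last axis. Then
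$$\mathbb E(\kappa^{d-1}\Sigma_\kappa)^p\le C\kappa^{1-p-\gamma p},$$
which is summable over powers of $2$. So almost surely $\Sigma_\kappa=O(\kappa^{1-d})$ for every $\gamma$. In particular the lattice is good.

It suffices to prove the formula for $f=1_P$ with $P$ convex. Let $\phi$ be a non-negative mollifier at scale $\delta=N^{-4d}$. There are dilates $P^\pm$ of $P$, with ratios $1\pm C\delta$, such that $1_{P^-}*\phi\le1_P\le1_{P^+}*\phi$. Apply Poisson summation to both bounds.

Since $|\hat\phi(\xi)|\le C(\delta|\xi|)^{-\gamma}$, the terms off the axis contribute $O(\delta^{-\gamma})$ by (1). On the axis, replacing $1_{P^\pm}*\phi$ by $1_P$ costs at most $CN^{2d}\sum_j\min(\delta,j^{-2})=O(1)$. As $\gamma$ is arbitrary, (b) follows. The same argument with $\kappa=1$ gives (a), since the terms with $j\neq0$ then contribute $O(1)$. ∎

### 2.3. Systems

We need some variants of the notion of a system. The sheets may lie in a torus $\mathbb T=\mathbb R^d/L$. The two direct sums may be replaced by closed subspaces $\mathcal X,\mathcal Y$, the compression of $T$ being $P_{\mathcal Y}T|_{\mathcal X}$. A sheet $E$ is a *set sheet* if the subspace contains all of $L^2(E)$.

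We also restrict the matrices that are *admissible*, in one of two ways.

- In a *real system* all symbols must be real.
- In a *double system* each sheet has two *halves* $E^+,E^-$ and carries $L^2(E^+)\oplus L^2(E^-)$. The block between two sheets must have a symbol of the form $\begin{pmatrix}\psi&\chi\\ \bar\chi&\bar\psi\end{pmatrix}$.

Real multipliers commute with $f\mapsto\overline{f(-\,\cdot)}$. So do the double blocks, if this map also exchanges the halves. We will often multiply the kernel of a multiplier by a smooth cutoff, which keeps the symbol bounded.

Write $X\to Y$ if solvability of $Y$ implies that of $X$. The following moves have this property, whatever other sheets are present.

*Cancellation.* Let $T_0$ be admissible, with a compression of closed range. Replace $\mathcal X$ by the kernel of the compression and $\mathcal Y$ by the orthogonal complement of its range. If $T$ solves the new system, then $\lambda T_0+T$ solves the old one for large $\lambda$, by the Schur complement formula. Taking for $T_0$ the identity between a left set sheet $A$ and a right one $B$ replaces them by $A\setminus B$ and $B\setminus A$.

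*Translation and swap.* In a double system, a set sheet may be replaced by $(E^++t,E^--t)$ or by $(E^-,E^+)$.

*Merging.* Two set sheets $A_1,A_2$ on the same side may be replaced by $A_1\cup A_2$ and $A_1\cap A_2$. To see this for left sheets, let $T_\cup,T_\cap$ be the corresponding columns of a solution, and use $T_\cup(f_1+f_2)+\varepsilon T_\cap f_2$. In the variables $u=f_1+f_2$ and $w=\varepsilon f_21_{A_1\cap A_2}$, this is $T_\cup u+T_\cap w+O(\varepsilon\|u\|)$. For right sheets take adjoints.

Now let $\Gamma$ be a lattice in $\mathbb R^d$ or a finite subgroup of $\mathbb T$. A *$\Gamma$-field* is a subspace $\mathcal X$ defined by requiring the restriction to each coset $x+\Gamma$ to lie in a space $\mathcal X_x$. We require $\mathcal X_x$ to be constant on each of finitely many $\mathcal H$-polytopes forming a fundamental domain. Set sheets give $\Gamma$-fields for every $\Gamma$, and a field remains a field when $\Gamma$ is enlarged.

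A *$\Gamma$-convolution* is a matrix whose entries are finite combinations of the $\tau_t$, $t\in\Gamma$. Between fields it acts coset by coset, through finitely many finite matrices. So it has closed range, and cancelling by it gives fields again. The *index*
$$\dim\mathcal X_x-\dim\mathcal Y_x,$$
in which both halves are counted, does not change.

Call a system of fields *null* if its index is the periodization of an $\mathcal H$-function with $\Phi=0$. This is preserved by such cancellations, by the moves on set sheets, and by enlarging $\Gamma$.

**Lemma 3.** *Consider a real or double system of $\Gamma$-fields. On a torus, assume that a homomorphism $s:\mathbb T\to\mathbb R/\mathbb Z$ is injective on $\Gamma$, and maps any left sheet and any right sheet (or any halves of them) into two arcs of total length less than $1$. Then some admissible $\Gamma$-convolution has a compression which, on each coset, is injective or surjective.*

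*Proof.* There are finitely many types of cosets, so a generic real linear combination gives a $T_0$ of maximal possible rank on all of them. Suppose that on some coset it has a kernel vector $v\ne0$ and a cokernel vector $w\neq0$. Then $\langle T_1v,w\rangle=0$ for every admissible $\Gamma$-convolution $T_1$, since otherwise $T_0+\varepsilon T_1$ would have larger rank.

Taking complex combinations gives $\langle\tau_tv_i,w_j\rangle=0$ for all $t\in\Gamma$ and all components $v_i,w_j$. But non-zero finitely supported functions on a lattice have non-zero convolution. The same holds on the cyclic group $\Gamma$, because the condition on the arcs prevents wrapping around. ∎

Suppose that a system contains two pairs of fields with
$$-\dim\mathcal X'_x\le\dim\mathcal X_x-\dim\mathcal Y_x\le\dim\mathcal Y'_x.\tag{2}$$
Using Lemma 3, cancel $\mathcal X$ against $\mathcal Y$, and then what is left of them against $\mathcal Y'$ and $\mathcal X'$. The first pair disappears. We say that it has been *absorbed* by the second.

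On the torus we use this as follows. Let a null system satisfy the hypothesis of Lemma 3 for a group $G$. Suppose it consists of a remainder, some set sheets to be kept, and some further set sheets, the absorbers. Assume that on each side the absorbers have larger measure than the kept sheets of the other side.

Adjoining to $G$ a suitable element of large prime order gives arbitrarily well equidistributed groups $G'$ on which $s$ is still injective. For these the total index is $o(|G'|)$, and a set of normalized measure $\mu$ has $(\mu+o(1))|G'|$ points in each coset. So (2) holds and the remainder can be absorbed.

## 3. Proof of the main lemma

We treat all systems of a given size at once. Fix a set $\Theta$ of parameters. In this section numbers, vectors, polytopes and operators are uniformly bounded families indexed by $\Theta$. The exceptions are integers, linear functionals and the vectors $h_0$ below, which do not depend on the parameter.

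Let $\mathcal P(\mathcal H)$ be the group generated by the indicators of convex $\mathcal H$-polytopes. Its elements are the families of $\mathcal H$-functions whose values, supports and numbers of hyperplanes of discontinuity are uniformly bounded.

A finitely supported integer function $\nu$ on the vectors $h$ has *order $r$* if $\sum\nu(h)p(h)=0$ for all real polynomials $p$ of degree at most $r$.

Consider lists $\ell_1,\dots,\ell_n$ of functionals with kernels in $\mathcal H$ for which the sets $P(h)=\{x:\ell_i(x)\le h_i\ \forall i\}$ are bounded. A translation invariant homomorphism $\varphi$ from $\mathcal P(\mathcal H)$ to an abelian group is *regular* if the following holds. For each such list, and each $h_0$ in an open dense subset of $\mathbb R^n$, there are integers $r,M\ge1$ such that every $\nu$ of order $r$ satisfies
$$M\sum_h\nu(h)\,\varphi\big(P(Nh_0+h)\big)=0\quad\text{for all large }N.\tag{3}$$
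Regular homomorphisms form a group. Every additive function of $\Phi$ is regular, since $\Phi(P(h))$ is a polynomial on a cone around a generic $h_0$. The converse is a variant of Hadwiger's description of valuations.

**Lemma 4.** *Every regular $\varphi$ is an additive function of $\Phi$.*

*Proof.* We use induction on the dimension $q$ and on $|\mathcal H|$.

If $|\mathcal H|=q$, the convex $\mathcal H$-polytopes are boxes, and $B(a)=\varphi(\prod[0,a_i])$ is additive in each $a_i$. Take the list $\pm x_i$ and an $h_0$ as in (3) giving a non-degenerate box. Choose integers $c_k$ such that, for $0\le j\le r$, the sum $\sum c_kk^j$ is $M'\ne0$ if $j=1$ and is $0$ otherwise. Let $\nu_a$ give weight $c_{k_1}\cdots c_{k_q}$ to the displacement of the upper faces by $(k_1a_1,\dots,k_qa_q)$.

If $\prod a_i=\prod b_i$, then $\nu_a-\nu_b$ has order $r$, and (3) gives $MM'^q(B(a)-B(b))=0$. Dividing $a_1$ and $b_1$ by $M|M'|^q$ beforehand, we get $B(a)=B(b)$. So $\varphi$ is an additive function of the volume.

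If $|\mathcal H|>q$, choose $W$ such that $\mathcal H'=\mathcal H\setminus\{W\}$ still has trivial intersection. By induction, after subtracting an additive function of $\Phi$, we may assume that $\varphi$ vanishes on $\mathcal P(\mathcal H')$. Then $\varphi(f)$ depends only on the jumps of $f$ across hyperplanes parallel to $W$.

Every convex $\mathcal H|W$-polytope $F(g)=\{y\in W:\ell_i(y)\le g_i\}$ is the only such jump of some $\mathcal H$-polytope. Indeed, extend the $\ell_i$ so that their kernels lie in $\mathcal H'$, and intersect $\{\ell_i\le g_i\}$ with one side of $W$ and with a large $\mathcal H'$-parallelepiped. By translation invariance it follows that $\varphi=\psi\circ\partial_W$ for a translation invariant homomorphism $\psi$ on $\mathcal P(\mathcal H|W)$.

Let all the support numbers $h$ of the polytope just built vary. On the open cone where the parallelepiped is large we have $\varphi(P(h))=\psi(F(g))$, where $h\mapsto g$ is linear and maps the cone onto the whole space. Hence $\psi$ is regular, and the induction on the dimension finishes the proof. ∎

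Let $\mathcal M$ be the algebra of multipliers whose symbols are bounded and uniformly continuous in $\xi$, uniformly in the parameter. Those whose kernels have uniformly bounded support are dense in it. Let $\mathcal A$ be the closed span of the *words*
$$m_01_{P_1}m_1\cdots1_{P_n}m_n\qquad(n\ge1),$$
where $m_i\in\mathcal M$ and the $P_i$ are convex $\mathcal H$-polytopes. This is a $C^*$-algebra, and indicators of large cubes form an approximate unit. Since $\tau_t\in\mathcal M$, the map $\varphi(P)=[1_P]$ defines a translation invariant homomorphism $\mathcal P(\mathcal H)\to K_0(\mathcal A)$.

**Lemma 5.** *This homomorphism is regular.*

*Proof.* We may assume that $P=P(h_0)$ is a non-empty simple polytope, and that each of the given hyperplanes either carries its own facet or misses $P$. For every face $F$, including $P$ itself, we use the following notation.

- $V_F$ is the linear space parallel to $F$.
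- $b_F=b_F(h)$ is linear in $h$ and satisfies $\ell_i(b_F)=h_i$ for all facets $i$ containing $F$.
- $u_F$ is the barycentric coordinate of the centre of $F$ in the barycentric subdivision of $P$.

The function $u_F$ vanishes on the facets not containing $F$. If $u_Fu_{F'}\not\equiv0$, then the two faces are nested and $b_F-b_{F'}$ is parallel to the larger one.

Let $\mathcal B\subset C(P)\otimes\mathcal M$ be the closed span of the functions $u(x)m(\xi)$ such that, for some face $F$, $u$ vanishes on the facets not containing $F$ and $m$ depends only on $\xi|V_F$. This is a unital $C^*$-algebra, and
$$p_h=\big(\sqrt{u_Fu_{F'}}\;e(\langle b_F-b_{F'},\xi\rangle)\big)_{F,F'}$$
is a projection over it.

*From $\mathcal B$ to $\mathcal A$.* Consider bounded sequences of operators indexed by $N$, modulo those tending to zero in norm. There, multiplication by $u(x/N)$, for $u\in C_c(\mathbb R^d)$, commutes with $\mathcal M$. This gives a representation of $C_0(\mathbb R^d)\otimes\mathcal M$.

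If $u$ vanishes near the facets not containing $F$, and the kernel of $m$ has bounded support in $V_F$, then for large $N$
$$1_{NP}\,u(x/N)\,m=1_{NP}\,u(x/N)\,m\,1_{NP}.$$
So compression to $NP$ defines a $*$-homomorphism $\mathcal B\to\ell^\infty(\mathcal A)/c_0(\mathcal A)$.

It sends $p_h$ to $U_NU_N^*$, where $U_N$ is the column with entries $1_{NP}\sqrt{u_F(x/N)}\,\tau_{-b_F}$. The polytopes $NP+b_F$ and $P(Nh_0+h)$ differ only within bounded distance of the facets not containing $F$, where $u_F=o(1)$. Hence $U_N^*U_N=1_{P(Nh_0+h)}+o(1)$. Thus (3) will follow from
$$M\sum\nu(h)[p_h]=0\quad\text{in }K_0(\mathcal B).\tag{4}$$

*A cocycle for $p_h$.* Choose linear coordinates for $\xi|V_F$. Let $\rho_{F,n}$, $n\in\mathbb Z^{\dim F}$, be the partition of unity by products of hat functions. The functions $u_F\rho_{F,n}$, taken separately for each parameter, form a partition of unity on $\Theta\times P\times\mathbb R^d$. All non-empty intersections of their open supports are contractible. By the nerve theorem, the nerve $\mathcal N$ of this cover has contractible components.

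Give each vertex the colour $(F,n\bmod2)$. There are finitely many colours, say $r$, and adjacent vertices have different colours. Order the colours, and use this order to define cup products.

On the intersection belonging to an edge of $\mathcal N$, the function $\langle b_F-b_{F'},\xi\rangle$ has uniformly bounded oscillation. Let $a_h$ be the real $1$-cochain given by its value at one chosen point. Then $a_h$ is linear in $h$, and the functions
$$\lambda=\langle b_F-b_{F'},\xi\rangle-\lfloor a_h\rfloor$$
are uniformly bounded. So $c_h=\delta\lambda=-\delta\lfloor a_h\rfloor$ is a bounded integer cocycle. It differs from the bounded cocycle $\omega_h=-\delta a_h$ by the coboundary of a bounded cochain.

Let $\nu$ have order $r$ and let $1\le k\le r$. Each value of $\omega_h^k$ is a polynomial of degree $k$ in $h$, so $\sum\nu(h)\omega_h^k=0$. Therefore
$$\sum\nu(h)\,c_h^k=\delta\beta_k\tag{5}$$
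for a bounded real cochain $\beta_k$. Modulo $1$, $\beta_k$ is a cocycle, hence the coboundary of a cochain $\zeta$ with values in $[0,1)$. Replacing $\beta_k$ by $\beta_k-\delta\zeta$ makes it integer valued and keeps it bounded.

*Passing to a finite complex.* Identify two simplices of $\mathcal N$ if they have the same colours and all the $c_h$, $h\in\operatorname{supp}\nu$, and all the $\beta_k$ agree on corresponding faces. The quotient $\mathcal N'$ is a finite $\Delta$-complex of dimension less than $r$, on which (5) still holds. Let $\phi_i$ be the barycentric coordinate of colour $i$.

Continuous functions on $\mathcal N'$ pull back to elements of $\mathcal B$. Indeed, by Stone–Weierstrass it is enough to check this for the product of the coordinates of a simplex, restricted to its open star. Its pull-back is a product of functions $u_F$ and a uniformly Lipschitz function of $\xi|V_{F'}$, where $F'$ is the largest face involved.

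Put $\lambda'_{ij}=\sum_l\phi_l\,c_h(l,i,j)$, with $c_h$ extended alternatingly. Then $\delta\lambda'=c_h$. So the projection $q_h=(\sqrt{\phi_i\phi_j}\,e(\lambda'_{ij}))$ defines a line bundle on $\mathcal N'$ with Chern class $[c_h]$, up to a universal sign. The matrices
$$\big(\sqrt{\phi_i\phi_j}\;e((1-t)\lambda_{ij}+t\lambda'_{ij})\big)_{i,j},\qquad0\le t\le1,$$
form a path of projections over $\mathcal B$. It is norm continuous because $\lambda$ and $\lambda'$ are bounded. At $t=0$ the projection is equivalent to $p_h$, through the matrix with entries $\sqrt{\phi_iu_{F'}}\,e(\langle b_F-b_{F'},\xi\rangle)$, where $F$ is the face of the colour $i$. So $[q_h]$ pulls back to $[p_h]$.

The class $y=\sum\nu(h)[q_h]\in K^0(\mathcal N')$ has rank zero. By (5), its additive characteristic classes $s_k(y)=\sum\nu(h)c_1(q_h)^k$ vanish in integral cohomology. Recall that for a class trivial on the $(2k-1)$-skeleton, $s_k$ is $k!$ times the class of the obstruction cocycle on the $2k$-cells, and that odd cells give no obstruction (see [AH]). Going up the skeleta, we get $1!\,2!\cdots r!\,y=0$. This proves (4). ∎

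*Proof of Lemma 1.* Let $\Theta$ be the set of all systems of size at most $R$ with $\Phi=0$. By Lemmas 4 and 5, the left and right sheets have the same class in $K_0(\mathcal A)$. So, after a fixed number of pairs of large cubes is added, a matrix over $\mathcal A$ maps the left space isometrically onto the right one. Approximate its entries by finite sums of words, keeping it invertible.

For each word $m_01_{P_1}\cdots1_{P_n}m_n$ acting on an unknown $f$, add the pairs $\langle P_1\rangle,\dots,\langle P_n\rangle$. They carry new unknowns $f_1,\dots,f_n$ and new outputs $1_{P_i}(f_i-m_if_{i+1})$, where $f_{n+1}=f$. Replace the word by $m_0f_1$. The result is the compression of a matrix of multipliers, and its Schur complement is the previous operator. So it is invertible. The number and diameters of the added pairs are bounded independently of the parameter. ∎

## 4. Folding

For a lattice $L$ with basis $l_1,\dots,l_d$, put $S_x=\{l\in L:x+l\in S\}$ and $m(x)=|S_x|$.

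**Lemma 6.** *Let $M,k$ be positive integers with $|m-M|\le k$. Suppose that each $S_x$ contains a translate of $\{il_1+jl_2:0\le i,j\le2k^2\}$. Consider the real system on $\mathbb T=\mathbb R^d/L$ with left sheets $\{m\ge M-k+j\}$, $1\le j\le2k$, and with $k$ right sheets equal to $\mathbb T$. If it is solvable, then $S$ has a Riesz basis of exponentials.*

*Proof.* Take $L=\mathbb Z^d$ and put $R=2k-1$. Give the monomial $X^iY^j$ the weight $i+kj$. Call it *low* if its weight is less than $Rk$, and *top* if its weight is $Rk$. There are $2k$ top monomials, namely $X^{(R-j)k}Y^j$ for $0\le j\le R$. Let $n_0$ be the number of low ones. The low and top monomials in the first two coordinates are linearly independent on each $S_x$, so $n_0\le M-k$.

Choose $M-k-n_0$ generic vectors $\theta$. Let $T_1f$ consist of the values $\hat f(n+\theta)$ and the low Taylor coefficients of $\hat f$ at $n$, in the first two variables, for all $n\in\mathbb Z^d$. Let $T_2f$ consist of the top Taylor coefficients.

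By Parseval's identity, these operators act on each vector $(f(x+l))_{l\in S_x}$ by pairing it with exponentials and monomials. Each generic $\theta$ raises the rank until it is full. So on each fibre $T_1$ is onto and $(T_1,T_2)$ is injective. Hence $T_1$ is onto, and $T_2$ identifies $\ker T_1$ with
$$\{F\in L^2(\mathbb T,\mathbb C^{2k}):F(x)\in H_x\},\qquad\dim H_x=m(x)-M+k.\tag{6}$$
The space $H_x$ depends only on $S_x$, so it takes finitely many values.

After a generic real change of basis, each $H_x$ projects isomorphically onto the first $\dim H_x$ coordinates. Applying $\operatorname{diag}(\mu,\mu^2,\dots,\mu^{2k})$ with $\mu\to0$ makes it converge to the span of those coordinates, which is the fibre of our real system. The hypothesis therefore gives bounded real $k\times2k$ matrices $a(n)$ which map (6) isomorphically onto $L^2(\mathbb T,\mathbb C^k)$. Thus $(T_1,aT_2)$ is invertible. After a small perturbation, $a(n)$ takes finitely many values and has no zero entries.

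It remains to imitate these functionals by point evaluations. Fix a value $a=(a_{sj})$, where $1\le s\le k$ and $0\le j\le R$. Let $r_j$ be the polynomial of degree less than $k$ with $r_j(s)=a_{sj}/a_{s,j+1}$. Put $p_R=1$ and
$$p_j=p_{j+1}\cdot\Big(\prod_{s=1}^k(X-s)+\delta_jr_j(X)\Big),\qquad g_j=p_j(X)\prod_{i<j}(Y+\delta_i).$$
Choose the distinct positive numbers $\delta_j$ successively so small that $p_0$ has only real simple roots. Let
$$Z_0=\bigcup_{j<R}\{p_j=0\}\times\{-\delta_j\},\qquad Z=Z_0\cup\{(1,0),\dots,(k,0)\}.$$

The set $Z_0$ has $n_0$ points. Going line by line shows that a combination of low monomials is determined by its values on $Z_0$. Each $g_j$ vanishes on $Z_0$ and equals the $j$-th top monomial plus low ones. Moreover, $g_j(s,0)/g_{j+1}(s,0)=a_{sj}/a_{s,j+1}$.

Consider a polynomial of weight at most $Rk$, with top coefficients $c_j$. By the above, its values on $Z$ correspond under an invertible matrix to the following numbers: the low coefficients, each modified by a combination of the $c_j$, and the sums $\sum_ja_{sj}c_j$.

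Apply this matrix, for $a=a(n)$, to the values
$$\hat f\big(n+(\varepsilon X,\varepsilon^kY,0,\dots,0)\big),\qquad(X,Y)\in Z.$$
Divide each entry by $\varepsilon^w$, where $w$ is the corresponding weight. The Taylor remainders have $\ell^2$ norm $O(\varepsilon^{Rk+1})\|f\|$, because $S$ is bounded. So, together with the values $\hat f(n+\theta)$, we obtain $(T_1,aT_2)+O(\varepsilon)$. For small $\varepsilon$, sampling at all these points is an isomorphism. ∎

Real symbols do not allow us to translate a single sheet. The next lemma removes this difficulty. There are two cases: the *symmetric case*, in which $S$ is centrally symmetric and we take $S=-S$, and the *asymmetric case*. A subset of a torus is *aperiodic* if no non-zero translation preserves it.

**Lemma 7.** *For every $n$ there is a null double system on a torus whose solvability implies Theorem 2 for $S$. It consists of a pair of $G$-fields and of set sheets, and has the following properties.*

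1. *The set sheets satisfy $E^-=-E^+$ in the symmetric case and $E^-=\emptyset$ in the asymmetric case.*
2. *On each side there are $n$ set sheets with $E^+$ non-empty and aperiodic.*
3. *For each of the two unit normals of each $W\in\mathcal H$, there is a further right set sheet whose half $E^+$ has a facet with that outer normal.*
4. *The preimage of $G$ in $\mathbb R^d$ is good. A homomorphism $s$ onto $\mathbb R/\mathbb Z$ is injective on $G$ and maps each half into an arc of length less than $1/10$.*

*Proof.* *Choice of the lattice.* Take $\beta$ and $L$ as in Lemma 2(b), with $N$ such that $M=|S|/\operatorname{covol}L$ is an integer. For almost every $\beta$, and all $\kappa$ and $M$,
$$\text{no non-zero vector of }\mathbb QL\text{ maps a facet hyperplane of }S\text{ onto a facet hyperplane of }S.\tag{7}$$
Indeed, this excludes countably many non-trivial analytic conditions on $\beta$.

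Let $g$ be the density of the image of $1_S\,dx$ under $\langle\beta_d,\cdot\rangle$. It is continuous by (1). In the asymmetric case choose $\beta_d$ so that $g$ has no centre of symmetry. This holds on a non-empty open set, since otherwise $\hat1_S$ would be real once the centroid is moved to $0$. Translate and dilate $S$ so that the convex hull of $\operatorname{supp}g$ is $[-1,1]$.

Fix a small $\varepsilon>0$ and let $\kappa\to\infty$. Choose $N\asymp\kappa^{4d}$ so that $(N-\varepsilon)\langle\beta_d,v\rangle\to0$ modulo $1$ for all vertices $v$ of the convex pieces of $S$. This is possible because Bohr sets are relatively dense. A further change of $N$ by $o(1)$ makes $M$ an integer.

By (1), the difference $N^d\hat1_S(jN\beta_d)-\varepsilon^d\hat g(j\varepsilon)$ tends to zero for each $j\ne0$, and is $O(|j|^{-d})$. Put $s(x)=N\langle\beta_d,x\rangle\bmod1$, taken in $[-\frac12,\frac12]$. Lemma 2(b) gives
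$$m=M_0+\alpha\,g(s/\varepsilon)+o(\alpha),\qquad\alpha=|\det\beta|(\kappa\varepsilon)^{d-1}\to\infty,\quad M_0=M-\alpha\varepsilon|S|.$$
Take $k=\lceil C\alpha\rceil$ with $C$ large. Then $k^2=o(N)$, so Lemma 6 applies. The resulting real system has index $m-M$, so it is null.

Call $c$ the *height* of the sheet $\{m\ge M_0+c\alpha\}$. This sheet lies between the sets $\{g(s/\varepsilon)>c\pm o(1)\}$. The sheets whose height exceeds the error term lie in $\{|s|\le\varepsilon\}$, and we call them *windows*. Each fixed range of heights in $(0,\max g)$ contains $\asymp\alpha$ windows.

Cancel all the other left sheets against right sheets, except for a bounded number of full ones which are needed below. There remain $\alpha\varepsilon|S|+o(\alpha)$ non-empty right sheets, most of them full.

*Covering.* Let $G$ be a finite subgroup which $s$ maps isomorphically onto a fine subgroup of $\mathbb R/\mathbb Z$. Let $E$ be a set sheet. For each of several $t\in G$, take two unused set sheets $U,U'$ from the other side, and join them to $E$ by the real multipliers $\tau_t+\tau_{-t}$ and $i(\tau_t-\tau_{-t})$. Cancellation leaves those $f\in L^2(E)$ for which
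$$f(y+t)+f(y-t)=0\quad(y\in U),\qquad f(y+t)-f(y-t)=0\quad(y\in U').\tag{8}$$
In particular, $f$ vanishes on $(U\cap U')\pm t$. What is left of the used sheets is put aside as part of a remainder.

**Claim.** Let $100\delta<u<1/20$. Suppose the sheets $U$ lie in $\{|s|\le u\}$ and all contain two fixed slabs, lying within $\delta$ of $s=u$ and of $s=-u$. Then boundedly many of them reduce a full sheet to a set sheet which lies between $\{||s|-3u|<\delta\}$ and $\{||s|-3u|\le3\delta\}$.

To see this, let $s(t)$ run through a fine net of the points at distance at least $u+\delta$ from $\pm3u$. The smaller set is not involved in (8). The translates of the two slabs cover the complement of the larger set, so $f$ vanishes there. If both $y+t$ and $y-t$ were in the larger set, then $|s(y)|\le u$ would force $|s(y)|\le3\delta$, contrary to the choice of $t$. So each condition in (8) only requires $f$ to vanish at certain points. This proves the claim.

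Fix $\delta$ very small. Apply the claim with $u=\varepsilon$ to windows of small height. We get any bounded number of right set sheets concentrated near $s=\pm z$, where $z=3\varepsilon$. Use some of these in the claim, with $u=z+3\delta$ and with $4\delta$ in place of $\delta$. We get any bounded number of left set sheets near $s=\pm z'$, where $z'=9\varepsilon+9\delta$. Call all of these sheets *thin*. In the symmetric case they are symmetric, because $m$ is even and our multipliers are real.

*Facets.* For each normal in 3, choose $y\ne0$ with $g(y/\varepsilon)>0$, taking different values of $g$ for different normals. These points are chosen before $\delta$.

Since $\int\partial_W1_S=0$, the set $S$ has facets with both normals of $W$. For large $N$, the function $s$ takes all values on each of them. By (7), $m$ jumps by one at their generic points. So some window $U$, which we reserve in advance, has a facet of the required orientation near $s=y$.

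Cancel $U$ against a thin right sheet by $\tau_t+\tau_{-t}$, with $s(t)$ close to $z-y$. Since $y\neq0$, each point is joined to at most one other, so this simply removes $U\pm t$ from the thin sheet. The facet is thereby copied into its half near $s=z$, with the normal reversed.

*The asymmetric case.* Choose $y$, again before $\delta$, with $g(y/\varepsilon)>g(-y/\varepsilon)$. A window of intermediate height contains a slab around $y$ and misses one around $-y$. Cancel it against a thin right sheet by $\tau_t+\tau_{-t}$, with $s(t)$ close to $-z-y$. This removes the part near $-z$ and leaves the part near $z$ unchanged.

Boundedly many right sheets obtained in this way, with $s(t)$ near $-z'-z$, likewise remove the part of a thin left sheet near $-z'$. We do this for all thin sheets still in use.

*The remainder.* For each right sheet that is not thin, use covering to make it vanish on $\{|s|\ge\frac12-11\varepsilon\}$. For this take windows with heights between $\frac14\max g$ and $\frac12\max g$. They contain a common slab of width $c\varepsilon$, where $c$ depends only on $g$. So $O(\varepsilon\alpha)$ windows suffice, and they are available if $\varepsilon$ was chosen small enough.

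All left sheets now lie in $\{|s|\le10\varepsilon\}$, so the hypothesis of Lemma 3 holds. Keep the thin sheets required by 2 and 3. Absorb everything else into sufficiently many further thin sheets, enlarging $G$ as in §2.3.

Divide each remaining sheet into halves according to the sign of $s$. The differences between points of a right half and of a left half lie in four separated slabs, around $\pm z\pm z'$. Given $\psi$ and $\chi$, cut off their kernels near $z-z'$ and $z+z'$ respectively. The real symbol $\psi+\bar\psi+\chi+\bar\chi$ then acts as the required block. So it suffices to solve the double system.

It remains to check aperiodicity. The facets of a kept sheet lie in $G$-translates of the folded facet hyperplanes of $S$. A non-trivial closed group of periods contains a non-zero element of finite order, and by (7) this element belongs to $G$. It therefore changes $s$, which is impossible for a period of a set lying in a thin slab. ∎

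## 5. Proof of Theorem 2

We reduce the double system of Lemma 7 to the empty system. From now on we identify a set sheet with its half $E^+$. In the symmetric case a swap is then the reflection $E\mapsto-E$. In both cases, a solution in the sense of §1 gives a solution of the double system, with $\chi=0$.

Two cancellations give
$$\langle E\rangle+\langle F\rangle\to\langle E\setminus F\rangle+\langle F\setminus E\rangle,$$
and any pair can be cancelled altogether. So we can *subtract* translates of pairs from one another.

For each $W\in\mathcal H$ fix an $\mathcal H$-parallelepiped $P_W$ with a facet parallel to $W$, taking $P_W=Q$ for the coordinate hyperplanes. The pairs $\langle\rho P_W\rangle$ will be called *tools*. Steps 2–4 use a number of tools which depends only on $\mathcal H$, and work for any $\rho>0$.

### Step 1. Making tools

We first produce non-empty sheets of arbitrarily small diameter. Take aperiodic sheets $E,F$ on one side and $Y$ on the other. Given $\delta>0$, the number $\gamma=\min_{|t|\ge\delta}|(Y+t)\setminus Y|$ is positive. The continuous function $|E\cap(F+t)|$ takes both zero and positive values. So merging gives a sheet $a$ with $0<|a|<\gamma/2$.

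Fix an interior point $z$ of $a$ and a fine finite subgroup $G_1$. Cancel $a+t$ against $Y$, successively for all $t\in G_1$ for which $z+t$ is outside the closure of the original $Y$. A neighbourhood of $z$ survives.

Suppose that a point $x\in a$ with $|x-z|\ge\delta$ survived too. Then at least $(\gamma-o(1))|G_1|$ points $x+t\in Y$ must have been removed earlier, by distinct points of $a\cap(x+G_1)$. There are only $(|a|+o(1))|G_1|$ such points, a contradiction. So the remaining sheet has diameter at most $2\delta$.

Place such a small sheet across an unused part of one of the facets in Lemma 7(3). Cancel if it is a left sheet, and merge if it is a right one. This intersects it with a half-space. Both normals of every $W$ are available, so we can cut it down to any convex $\mathcal H$-polytope that it contains.

In this way make one pair of small cubes, and the required number of much smaller tools. Translate them all close to the origin, and absorb everything else into the pair of cubes. We can now regard the system as lying in $\mathbb R^d$, since a solution there is transferred to the torus by cutting off and periodizing its kernels.

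We are left with the tools and a null system $X$ of $\Gamma$-fields in $\mathbb R^d$, where $\Gamma$ is good.

### Step 2. Shrinking the boundary

*For every $\varepsilon>0$, the system $X$ and a number of cube tools depending only on $d$ reduce to a null system $Y$ of set sheets with total perimeter less than $\varepsilon$.*

We first show how to increase the number of pairs. By subtraction make $\langle R_1\rangle$ and $\langle R_2\rangle$, where $R_i$ is a rod of $10n$ cubes of side $\eta$ along the $i$-th axis. This is possible if $10n\eta\le\rho$. A cube of one rod can be cancelled against a cube of the other with no further overlap. So we can remove the right $R_1$ and the left $R_2$, and keep every tenth cube of the other two rods.

The difference sets of a remaining left cube and a remaining right cube are separated from one another, and so are the sum sets. By cutting off kernels, we can therefore prescribe an admissible block independently for any two cubes. The same holds between these cubes and any sheet lying in a cube of side $\eta$. So, as long as we only translate and cancel such sheets, we may treat the two rows as $n$ pairs $\langle\eta Q\rangle$.

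Let the index of $X$ be the periodization of $f$, where $\Phi(f)=0$. For each $W$, the jumps of $f$ across hyperplanes parallel to $W$ have total integral zero. Approximating them by small congruent $(d-1)$-dimensional cubes, we can write
$$\nabla f=\sum_{i=1}^K(\nu_i-\tau_{t_i}\nu_i)+\sigma,\qquad\|\sigma\|<\varepsilon.\tag{9}$$
Here each vector measure $\nu_i$ has an integrable density on finitely many hyperplanes parallel to $\mathcal H$. We remove the terms of this sum by repeated folding.

*One round.* Let $L_0$ be a good lattice for which $X$ is a system of fields. Choose a finite union of boxes $C$ such that $\tilde C$ is a fundamental domain for $L_0$, where $\tilde C=C\sqcup(-C)$ in the symmetric case and $\tilde C=C$ otherwise. To find it, cover the torus by small boxes which do not overlap their images under the relevant translations and reflections, and remove from each box the images of the earlier ones.

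By Dirichlet's theorem there are integers $N\to\infty$ and vectors $t_i'\in t_i+L_0/N$ with $Nt_i'\to0$. Let $m$ be the index of $X$ for $L_0/N$. By Lemma 2(a), $|m|\le D=\lceil N^{1/4}\rceil$. Put $\eta=N^{-1/2}$.

Make a pair $\langle\eta Q\rangle$ and absorb $X$ into it, as (2) allows. One more application of Lemma 3 leaves fields of dimensions $\max(m,0)$ and $\max(-m,0)$. Next make two rows of $O(D)$ cubes. From them cut $D$ pairs $\langle C/N\rangle$, keeping enough cubes to serve as tools in the next round.

A sheet $C/N$ has exactly one point in each coset, counting both halves. Using Lemma 3, cancel the two fields against these sheets one at a time. The fields disappear. What remains are the right sheets $(C/N)\cap\{m<j\}$ and the left sheets $(C/N)\cap\{m>-j\}$, for $1\le j\le D$. By the coarea formula, their total perimeter is at most
$$\|\nabla m\|+O(DN^{1-d})=\|\nabla m\|+o(1),\tag{10}$$
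where $\|\nabla m\|$ is the variation over one period.

The signed sum of the indicators of all the new halves is $f'=m1_{\tilde C/N}$. Periodize the $\nu_i$ and restrict them to $\tilde C/N$. We obtain (9) for $f'$, with the vectors $t_i'$ and with $\|\sigma\|$ increased by $o(1)$.

Indeed, there are two new errors. One is the jump of $f'$ on the boundary of $\tilde C/N$, of mass $O(DN^{1-d})$. The other is the mass of the periodized $\nu_i$ within distance $|t_i'|$ of that boundary. As $L_0$ is good, no non-zero vector of $L_0^*$ is normal to a member of $\mathcal H$. So, by the Riemann–Lebesgue lemma, the images of $|\nu_i|$ under $x\mapsto Nx$ become equidistributed modulo $L_0$. Since $Nt_i'\to0$, the second error tends to zero as well.

*The sequence of rounds.* In the first round take $L_0=\Gamma$. After it the system consists of set sheets, so any good lattice may be used.

By Lemma 2(b) and Fubini's theorem, almost every vector belongs to a good lattice. Suppose $t_K\ne0$. For almost every $L_0$, each of the vectors $t_K+y$, $y\in\mathbb QL_0\setminus\{0\}$, belongs to a good lattice. A round with such an $L_0$ replaces $t_K$ by one of them. In the next round use a good lattice containing that vector. Then $t_K'=0$ and the term disappears.

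After finitely many rounds no terms are left in (9). Now (10) shows that the perimeter is less than $\varepsilon$. Each round takes place inside the rows made by the previous one, so only the first round uses any of the original tools.

### Step 3. Making stacks

Let $\eta$ be small and use it as the unit of length, so that the tools have size $\rho/\eta$. Fix a convex $\mathcal H$-polytope $P$ inside the cube $K=[-b,b]^d$.

*A number of tools independent of $\rho$ and $\eta$ yields the pair $\langle P+Z\rangle$, where $Z=10b\{1,\dots,n\}^{d-1}\times\{0\}$ and $n=\lfloor c\rho/\eta\rfloor$.*

Call a product set a *grid* if one factor is $\{0\}$ and each of the others has $n$ points, $10b$-separated and of size $O(n)$. We use two operations.

*Slicing.* Let $E$ have diameter $O(n)$ and lie in $\{|x_d|\le b\}$, and let $W\ne\{x_d=0\}$. We can remove from $\langle E\rangle$ any $O(n)$ slabs parallel to $W$ with a common bounded width. To do so, cut from $\langle\rho P_W\rangle$ a plate of that width, and subtract it repeatedly. Between subtractions, slide the plate along $W$ so that its part in $\{|x_d|\le b\}$ has not been used before. There is room for this if $c$ is small. At the end, cancel the remains of the plate.

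In particular, slicing a flat box gives $\langle K+Z\rangle$ for every grid $Z$.

*Moving.* Suppose that we have $\langle P'+Z\rangle$, with $P'\subset K$ and $Z_j=\{0\}$. Let $Z'$ be a grid with $Z'_i=\{0\}$ for some $i\ne j$, which agrees with $Z$ in all factors other than $i$ and $j$. Subtract the $k$-th layer of $P'+Z$ in direction $i$ from the $k$-th layer of $K+Z'$ in direction $j$, for $k=1,\dots,n$. No other layers overlap. This gives $\langle(K\setminus P')+Z'\rangle$, and one more subtraction gives $\langle P'+Z'\rangle$. A bounded number of such steps leads from any grid to any other.

Now start from $K$ and impose the inequalities $\ell\le h$ defining $P$ one at a time. A facet parallel to $\{x_d=0\}$ needs a single subtraction. For any other facet, fix $\omega>4\max_K|\ell|$ and move to a grid in $\{x_d=0\}$ on which $\ell$ takes values in $\omega\mathbb Z$. Then remove the slabs $\{h+j\omega\le\ell\le h+(j+\frac12)\omega\}$. Finally move to the required grid. This proves the assertion.

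Call the two sheets $P+Z$ *stacks*, and the copies of $P$ their *particles*. The *top* of a left stack is its lexicographically last remaining particle, and the top of a right stack is its first.

The difference between the grid points of a right top and a left top is attained by no other two particles of those stacks. So any multiplier between the two tops can be applied, after cutting off its kernel, without affecting the other particles. Consequently, the tops of several stacks can be translated and cancelled as if they were separate sheets. In particular, tops which form a solvable system can be removed.

### Step 4. Removing the system one cube at a time

We fix some constants, all depending only on $\mathcal H$. Choose convex $\mathcal H$-polytopes $P_1=Q,P_2,\dots,P_r$ such that the $\Phi(P_i)$ form a basis for the real span of the values of $\Phi$. Write a vector in this span as
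$$y=\sum z_i(y)\Phi(P_i)+\{y\},$$
where the $z_i(y)$ are the integer parts of its coordinates.

Each $\{y\}$ equals $\Phi(c(y))$ for some system $c(y)$ of bounded size, which we take to be empty if $\{y\}=0$. Indeed, the map $(\lambda_j)\mapsto(\sum_j\lambda_j^q)_{q=1}^d$ is open near $(1,\dots,d)$. So, by homogeneity, for all small $t$ there are $\lambda_j$ close to $j$ with
$$t\,\Phi(P_i)=\sum_{j=1}^d\big(\Phi(\lambda_jP_i)-\Phi(jP_i)\big).$$
Boundedly many such sums give $\{y\}$.

Make a sufficient bounded number of pairs of stacks, all on the same grid. Their particles are the $P_i$ and sufficiently large fixed dilates of the $P_W$. Make also one pair of *solid cubes* with integer side comparable to $\rho/\eta$.

Let $Y$ be given by Step 2. Assume first that $\Phi(Y)=0$, where only the halves $E^+$ are counted. In the asymmetric case this is what being null means.

Cut the sheets of $Y$ by the unit grid. If $\eta$ is small, each cube meets at most one facet hyperplane of $Y$ in each direction, so its content has bounded size. The number of cubes which are neither empty nor full is at most $C\varepsilon\eta^{1-d}$. For small $\varepsilon$ this is less than the number of particles in a stack. By the isoperimetric inequality, the total volume of the sheets is also less than that of a solid cube.

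Treat the sheets of $Y$ in turn. Take their cubes in decreasing lexicographic order on the left, and in increasing order on the right. A full cube is cancelled against the top unit cube of the solid cube on the other side. As in Step 3, no other cubes overlap.

Let $x_1,x_2,\dots$ be the contents of the partly filled cubes, each regarded as a system, and put $y_k=\Phi(x_1+\dots+x_k)$. We maintain the following state. After $x_k$ has been treated, all that remains of $x_1,\dots,x_k$ and of the particles used so far is a copy of $c(y_k)$, lying on the tops of some stacks.

To treat $x_k$, use tops of the stacks not occupied by $c(y_{k-1})$, as follows.

1. Take a pair $\langle Q\rangle$ and cancel $x_k$ against the cube on the other side. This leaves, on two tops, a system with the same $\Phi$ as $x_k$.
2. For each $i$, take $z_i(y_k)-z_i(y_{k-1})$ right particles $P_i$, or the corresponding number of left ones if the difference is negative. These numbers are bounded.
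3. By subtracting large particles, make the pair $\langle E\rangle$ for each sheet $E$ of $c(y_k)$. Keep $c(y_k)$, and take its copy with the two sides exchanged.

Together with $c(y_{k-1})$, the sheets taken in 1–3 form a system of bounded size with $\Phi=0$. Make the pairs supplied by Lemma 1, again by subtracting large particles. The resulting system is solvable, so it can be removed. This restores the state.

The bounds in Lemma 1 determine in advance how many stacks are needed and how large their particles must be. Each stack loses at most one particle for each $k$, so none runs out.

Since $\Phi(Y)=0$, the last $y_k$ is an integer multiple of $\Phi(Q)$. So the last $c(y_k)$ is empty. Moreover, for each type of particle other than $Q$, equal numbers have been taken from the two sides. Comparing volumes shows that the numbers of remaining unit cubes, in the stacks and solid cubes together, agree as well. Cancel all that remains, top against top. We reach the empty system.

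Finally, in the symmetric case we only know that $y=\Phi(Y)$ changes sign under reflection. Its volume component is zero, so the count of cubes above gives $|y|\le C\varepsilon\eta^{1-d}$. Make pairs of stacks of the $P_i$, and shorten them to $|z_i(-y/2)|$ particles by cancelling tops. Make also the pairs belonging to the sheets of $c(-y/2)$.

These split into two systems, with $\Phi=-y/2$ and $\Phi=y/2$. Reflect all sheets of the second, which changes its $\Phi$ to $-y/2$. Adding both to $Y$ gives a system with $\Phi=0$ and, in the original units, with perimeter $O(\varepsilon)$. The previous argument applies to it, with fresh tools and a smaller $\eta$.

Thus the system of Lemma 7 is solvable, and Theorem 2 is proved. ∎

## 6. Remarks on the proof

The proof does not extend the second assertion of Theorem 1. Lemma 6 uses tight clusters of frequencies, so by stability we only get $\Lambda\subset q^{-1}\mathbb Z^d$ for all large $q$. We do not know whether $q=1$ is possible whenever $S\subset[0,1]^d$. We obtain no useful estimate for the Riesz bounds, and we have not addressed the converse of Theorem 2 for non-convex polytopes.

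Folding, and the passage to unions and intersections, come from [KN1, KN2]. The projections $p_h$ imitate the line bundles on a toric variety. Rounding a bounded real primitive to an integer one is familiar from quantitative topology, see [CDMW]. It is the step which makes up for the missing directions of cuts. The end of the proof of Lemma 1 is Higman's linearization, and the greedy matching in Step 1 is a standard comparison argument from topological dynamics.
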